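\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mumax}{\mu_{\max}}

\begin{document}

\title{Sharp Bounds for Sections of Semistable Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a semistable sheaf of rank $r$ and slope $\mu\geq 0$ on $\PP^n$, in any characteristic. We prove that $h^0(E)\leq r\binom{\mu+n}{n}$, with equality only for direct sums of line bundles. We find the exact maximum of $h^0(E)/r$ at every slope in $\frac1n\mathbb{Z}_{\geq 0}$, and along a sequence of slopes tending to $0$. As an application, we remove the rank-dependent shift from the Le Potier--Simpson estimate on every normal projective variety, and we give a sharp form of that estimate for pure sheaves.
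\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field, and $X$ be a normal projective variety of dimension $n$ with a very ample divisor of degree $d$. A semistable sheaf $E$ on $X$ of rank $r$ and slope $\mu\geq 0$ has a limited number of sections:
\begin{equation}\label{eq:LPS}
h^0(E)\leq rd\binom{\mu/d+c+n}{n},
\end{equation}
where the shift $c$ depends on the rank. This is the estimate of Le Potier and Simpson, which is a main ingredient in the construction of moduli spaces of sheaves (\cite{S}, \cite[Section 3.3]{HL}). Langer \cite[Theorem 3.3]{L2} proved it in all characteristics, with $c$ of order $\log r$. The proofs restrict $E$ to a curve, and the shift accounts for the instability of the restriction.

What is the best bound, and does the rank have to appear in the shift at all? The basic case is $X=\PP^n$, where this is the higher-dimensional analogue of Clifford's problem. We ask for the function
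$$\beta(\mu):=\sup\big\{h^0(E)/\rk E \mid E \text{ is semistable on $\PP^n$ of slope at most } \mu\big\}.$$
Note that \eqref{eq:LPS} does not even show that $\beta(\mu)$ is finite. For $n=2$, Coskun, Huizenga, and Raha \cite{CHR} found a bound which is attained by twists of Steiner bundles. We know of no sharp bound valid in all ranks for $n\geq 3$.

Our main result is Theorem \ref{T:main}. It says that $\beta(\mu)\leq\binom{\mu+n}{n}$ for all $n$ and $\mu\geq 0$, and that
$$\beta\Big(m+\frac pn\Big)=\frac{m+n+1}{m+n+1-p}\binom{m+n}{n}\qquad (m\geq 0,\ 0\leq p\leq n).$$
These maxima are attained by twisted exterior powers of the tangent bundle. The value $\binom{\mu+n}{n}$ is attained only by sums of line bundles (Proposition \ref{P:equality}). In Theorem \ref{T:small} we compute $\beta$ on a second infinite set of slopes, which gives its asymptotics at $0$. We do not determine $\beta$ at the remaining slopes. In particular, we do not recover the finer results of \cite{CHR} on the plane. However, we show that at every slope $\beta$ can be computed from homogeneous bundles alone (Proposition \ref{P:homogeneous}).

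The proof of the bound uses no restriction theorem. We filter the trivial bundle $H^0(E)\otimes\OO$ by the order of vanishing at a moving point. Comparing degrees bounds the average order of vanishing, and this in turn bounds the number of sections. The filtration is the one behind Wronskians and the Pl\"ucker formula (e.g., \cite{LT}), and comparing slopes along such a filtration is the idea of Bost's slope method \cite{Bo}. The final count is similar to the one in Fujita's bound for the volume of a Fano manifold \cite{Fu}.

We return to general varieties in Section \ref{S:application}. Theorem \ref{T:variety} says that \eqref{eq:LPS} holds with $c=0$, in every characteristic. Theorem \ref{T:pure} treats pure sheaves of a given multiplicity. In that case the bound is attained by line bundles on hypersurfaces.

\subsection*{Notations and Conventions}
The characteristic of $k$ is arbitrary. We write $\PP=\PP^n$ for the space of lines in $V=k^{n+1}$, where $n\geq 1$. Its cotangent bundle is $\Omega$, and $Q=(V\otimes\OO)/\OO(-1)$. Their slopes are $-\frac{n+1}{n}$ and $\frac1n$. All sheaves are coherent. Semistable means torsion-free and slope semistable, except for the pure sheaves in Section \ref{ss:pure}. The largest slope of a nonzero subsheaf of $E$ is $\mumax(E)$. If it is negative, then $h^0(E)=0$. For a real number $x$ we put
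$$b(x):=\binom{x+n}{n}=\frac{(x+1)(x+2)\cdots(x+n)}{n!}.$$

\section{Jets of Sections}

We first recall the two facts on semistability that we need.

\begin{lemma}\label{L:standard} Let $E$ and $F$ be semistable sheaves on $\PP$.
\begin{enumerate}
\item $E\otimes F$ modulo torsion is semistable.
\item If $\pi:X\to\PP$ is a finite surjective morphism from a normal variety, then $\pi^*E$ modulo torsion is semistable with respect to $\pi^*\OO(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In characteristic $0$, these are \cite[Theorem 3.1.4 and Lemma 3.2.2]{HL}. In positive characteristic, all Frobenius pull-backs of a semistable sheaf on $\PP$ are semistable \cite[Theorem 2.1]{MR}. Sheaves with this property satisfy (1) by \cite[Theorem 3.23]{RR}; see also \cite[Theorem 6.1]{L1}. For (2), pull-back by a separable finite morphism preserves semistability, by Galois descent of the Harder--Narasimhan filtration. For a large power $q$ of the characteristic, the field $k(X)\cdot k(\PP)^{1/q}$ is separable over $k(\PP)^{1/q}$. So the pull-back of $E$ to the normalization of $X$ in this field is semistable, and hence so is the pull-back to $X$.
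\end{proof}

A vector bundle on $\PP$ is called {\em homogeneous} if it carries a $\GL(V)$-linearization.

\begin{observation}\label{ob:irreducible}
The bundles $\Lambda^pQ$ and $\Omega$ are semistable. For any torsion-free sheaf $E\neq 0$ and any $i\geq 0$,
\begin{equation}\label{eq:twist}
\mumax(E\otimes S^i\Omega)\leq\mumax(E)-\tfrac{n+1}{n}\,i.
\end{equation}
\end{observation}
\begin{proof}
The maximal destabilizing subsheaf of a homogeneous bundle is unique, so it is a homogeneous subbundle. The stabilizer of a point acts irreducibly on the fibers of $\Lambda^pQ$ and $\Omega$, which gives the first statement.

If $E$ is semistable, then so is $E\otimes\Omega^{\otimes i}$ by Lemma \ref{L:standard}. Its quotient $E\otimes S^i\Omega$ is torsion-free of the same slope, and hence is semistable too. In general, we apply this to the Harder--Narasimhan factors of $E$.
\end{proof}

Let $E$ be a torsion-free sheaf of rank $r>0$ on $\PP$, and put $W=H^0(E)$. Let $U$ be the open set on which $E$ is locally free. Its complement has codimension at least $2$. So the degree of a coherent sheaf on $U$ is well-defined and additive in exact sequences, and $\mumax$ can be computed on $U$.

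On $U$ we have the bundles $P^i(E)$ of principal parts, with $P^{-1}(E)=0$. They fit into exact sequences
$$0\to E\otimes S^i\Omega\to P^i(E)\to P^{i-1}(E)\to 0.$$
Taking jets of sections gives compatible maps $j_i:W\otimes\OO_U\to P^i(E)$. Let $K_i$ be the kernel of $j_{i-1}$. We obtain a filtration
$$W\otimes\OO_U=K_0\supseteq K_1\supseteq K_2\supseteq\cdots,\qquad K_i/K_{i+1}\hookrightarrow (E\otimes S^i\Omega)|_U.$$
For $x\in U$ and large $i$, the map $W\to E_x/\mathfrak{m}_x^{i}E_x$ is injective by Krull's theorem. Then $K_i$ is torsion-free of rank $0$, so the filtration is finite.

\begin{definition} The {\em vanishing sequence} of $E$ is given by $a_i:=\rk(K_i/K_{i+1})$.
\end{definition}
By construction,
\begin{equation}\label{eq:ranks}
\sum_i a_i=h^0(E)\quad\text{ and }\quad 0\leq a_i\leq r\binom{i+n-1}{n-1}.
\end{equation}

\begin{proposition}\label{P:average}
If $\mumax(E)\leq\mu$, then
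$$\sum_i i\,a_i\leq\frac{n\mu}{n+1}\,h^0(E).$$
\end{proposition}
\begin{proof}
Each $K_i/K_{i+1}$ is a subsheaf of $(E\otimes S^i\Omega)|_U$ of rank $a_i$. So by \eqref{eq:twist},
\[
0=\deg(W\otimes\OO_U)=\sum_i\deg(K_i/K_{i+1})\leq\sum_i a_i\Big(\mu-\frac{n+1}{n}\,i\Big).\qedhere
\]
\end{proof}

\begin{example} For $E=\OO(m)$ with $m\geq 0$, we have $a_i=\binom{i+n-1}{n-1}$ for $i\leq m$, and $a_i=0$ otherwise. The monomials of degree at most $m$ in $n$ variables have average degree $\frac{nm}{n+1}$. So equality holds in Proposition \ref{P:average}.
\end{example}

\section{Sheaves on Projective Space}

For $\mu\geq 0$, we write $\mu=m+t$ with $m\in\mathbb{Z}_{\geq 0}$ and $0\leq t\leq 1$, and define
$$B(\mu):=\frac{m+n+1}{m+n+1-nt}\,b(m).$$
At $t=1$ the right-hand side is $b(m+1)$. So $B$ is well-defined, and it agrees with $b$ at the integers. On $[m,m+1]$ the function $1/B$ is affine, while $1/b$ is strictly convex because its logarithm is. Hence
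\begin{equation}\label{eq:Bb}
B(\mu)\leq b(\mu),\quad\text{with equality if and only if }\mu\in\mathbb{Z}.
\end{equation}

\begin{theorem}\label{T:main}
Let $E$ be a torsion-free sheaf of rank $r$ on $\PP$ with $\mumax(E)\leq\mu$, where $\mu\geq 0$. Then
$$h^0(E)\leq rB(\mu)\leq r\binom{\mu+n}{n}.$$
If $\mu=m+p/n$ for integers $m\geq 0$ and $0\leq p\leq n$, then the first bound is attained by the semistable bundle $(\Lambda^pQ)(m)$.
\end{theorem}
\begin{proof}
Write $\mu=m+t$ as above. By Proposition \ref{P:average} and \eqref{eq:ranks},
\begin{equation}\label{eq:count}
\begin{split}
\Big(m+1-\frac{n\mu}{n+1}\Big)h^0(E)&\leq\sum_i(m+1-i)\,a_i\\
&\leq r\sum_{i=0}^m(m+1-i)\binom{i+n-1}{n-1}.
\end{split}
\end{equation}
In the second step we dropped the terms with $i>m$, none of which is positive. The last sum is equal to
$$\sum_{j=0}^m b(j)=\binom{m+n+1}{n+1}=\frac{m+n+1}{n+1}\,b(m).$$
The coefficient of $h^0(E)$ in \eqref{eq:count} is $\frac{m+n+1-nt}{n+1}>0$. Dividing by it, we get $h^0(E)\leq rB(\mu)$. The second bound is \eqref{eq:Bb}.

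By Observation \ref{ob:irreducible}, $(\Lambda^pQ)(m)$ is semistable of rank $\binom np$ and slope $m+p/n$. The Koszul complex gives a resolution
$$0\to\OO(m-p)\to V\otimes\OO(m-p+1)\to\cdots\to\Lambda^pV\otimes\OO(m)\to(\Lambda^pQ)(m)\to 0.$$
Since $m-p\geq -n$, these line bundles have no higher cohomology. So the number of sections does not depend on the characteristic. As $\Lambda^pQ\cong\Omega^{n-p}(n+1-p)$, Bott's formula \cite[Chapter I, \S1.1]{OSS} gives
\[
h^0\big((\Lambda^pQ)(m)\big)=\binom{m+n+1}{p}\binom{m+n-p}{n-p}=\binom np\frac{m+n+1}{m+n+1-p}\,b(m).\qedhere
\]
\end{proof}

\begin{example} On $\PP^3$, the first few values are
$$\begin{array}{c|ccccccc}
\mu&0&1/3&2/3&1&4/3&5/3&2\\ \hline
\beta(\mu)&1&4/3&2&4&5&20/3&10
\end{array}$$
\end{example}

\subsection{The Case of Equality}

\begin{proposition}\label{P:equality}
In Theorem \ref{T:main}, we have $h^0(E)=r\binom{\mu+n}{n}$ if and only if $\mu$ is an integer and $E\cong\OO(\mu)^{\oplus r}$.
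\end{proposition}
\begin{proof}
Suppose that equality holds. By \eqref{eq:Bb}, $\mu=m$ is an integer. If $n=1$, then $E$ is a sum of line bundles of degree at most $m$, and the claim is clear. So let $n\geq 2$.

Equality in \eqref{eq:count} forces $a_i=r\binom{i+n-1}{n-1}$ for $i\leq m$. These numbers already add up to $h^0(E)$, so $K_{m+1}=0$. Thus $j_m$ is an injective map between bundles of the same rank on $U$. Its determinant is a nonzero section of a line bundle of degree
$$\deg P^m(E)=r\,b(m)\big(\mu(E)-m\big)\leq 0.$$
Hence $\mu(E)=m$, and $j_m$ is an isomorphism. In particular, $(E\otimes S^m\Omega)|_U$ is a subbundle of a trivial bundle.

Let $L$ be a line contained in $U$. Since $\Omega|_L\cong\OO(-2)\oplus\OO(-1)^{\oplus(n-1)}$, the bundle $S^m\Omega|_L$ has $\OO(-m)$ as a summand. So $E(-m)|_L$ has degree $0$ and embeds in a trivial bundle. It follows that $E|_L\cong\OO(m)^{\oplus r}$.

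Fix $x\in U$ and a general hyperplane $H=\{\ell=0\}$ through $x$. Then $H\setminus U$ has dimension at most $n-3$, so the lines $L\subseteq H\cap U$ through $x$ cover a dense subset of $H$. We trivialize $\OO(1)$ near $x$, and let $v$ be any vector in the fiber of $E$ at $x$. We claim that for $0\leq i\leq m$ there is $s_i\in H^0(U,E(-i))$ whose $(m-i)$-jet at $x$ is $\ell^{m-i}v$.

For $i=0$ this holds because $j_m$ is an isomorphism. Suppose that $s_i$ is given and $i<m$. On each line $L$ as above, $s_i$ is a section of $\OO(m-i)^{\oplus r}$ vanishing to order greater than $m-i$ at $x$, so it is zero. Hence $s_i$ vanishes on $H\cap U$, and we can take $s_{i+1}=s_i/\ell$.

Letting $v$ run through a basis, the sections $s_m$ give a map $\OO_U^{\oplus r}\to E(-m)|_U$ which is invertible at $x$. Both sides have degree $0$, so it is an isomorphism. Therefore $E^{**}\cong\OO(m)^{\oplus r}$. This bundle is globally generated, and its subsheaf $E$ has the same number of sections. So $E=E^{**}$. The converse is obvious.
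\end{proof}

\subsection{Small Slopes}
In this subsection $n\geq 2$. For slopes close to $0$ we get a better bound by applying Theorem \ref{T:main} to the relations among the sections. Put
$$\varphi(s):=\frac{s}{b(s)-1}\qquad(s>0).$$
Its reciprocal is a polynomial of degree $n-1$ with positive coefficients. So $\varphi$ decreases strictly to $0$. Note that $\varphi(1)=1/n$.

\begin{lemma}\label{L:kernel}
Let $E$ be torsion-free, $W\subseteq H^0(E)$ be a subspace, and $M$ be the kernel of $W\otimes\OO\to E$. If $M\neq 0$ and $\mumax(M)=-\sigma$, then $\sigma>0$ and $\mumax(E)\geq\varphi(\sigma)$.
\end{lemma}
\begin{proof}
Since $M$ lies in a trivial bundle, $\sigma\geq 0$. Let $M_1\subseteq M$ be a semistable subsheaf of slope $-\sigma$, and $\rho$ be its rank. Let $W_1\subseteq W$ be the smallest subspace such that $M_1\subseteq W_1\otimes\OO$, and $w$ be its dimension. By minimality, $W_1^*\to\Hom(M_1,\OO)$ is injective. The dual $M_1^*$ is semistable of slope $\sigma$, so $w\leq\rho\,b(\sigma)$ by Theorem \ref{T:main}.

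The sheaf $M_2=M\cap(W_1\otimes\OO)$ has rank $\rho_2\geq\rho$ and slope at most $-\sigma$. The quotient $(W_1\otimes\OO)/M_2$ is a nonzero subsheaf of $E$. So $w>\rho_2\geq\rho$, which forces $\sigma>0$. Moreover,
\[
\mumax(E)\geq\frac{\sigma\rho_2}{w-\rho_2}\geq\frac{\sigma\rho}{w-\rho}\geq\varphi(\sigma).\qedhere
\]
\end{proof}

\begin{theorem}\label{T:small}
Let $s\geq 1$ be a real number, and $E$ be a torsion-free sheaf of rank $r$ on $\PP$ with $\mumax(E)\leq\varphi(s)$. Then
$$h^0(E)\leq r\,\frac{b(s)}{b(s)-1}.$$
If $s$ is an integer, then the bound is attained by a semistable bundle of slope $\varphi(s)$.
\end{theorem}
\begin{proof}
Let $E'$ and $M$ be the image and the kernel of $H^0(E)\otimes\OO\to E$, and $r'$ be the rank of $E'$. We may assume that $M\neq 0$. Since $\varphi$ is strictly decreasing, Lemma \ref{L:kernel} gives $\mumax(M)\leq -s$. So
$$s\big(h^0(E)-r'\big)\leq-\deg M=\deg E'\leq r'\varphi(s).$$
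This is the bound, because $r'\leq r$.

Now let $s$ be an integer, and $E_s$ be the cokernel of the map $\OO(-s)\to\OO^{\oplus b(s)}$ given by all monomials of degree $s$. It is a bundle of rank $b(s)-1$ and slope $\varphi(s)$, with $b(s)$ sections. Its semistability is known \cite{Fl,Br}, and it also follows from Lemma \ref{L:kernel}. Indeed, let $F$ be the last Harder--Narasimhan quotient of $E_s$, and $W\neq 0$ be the image of $k^{b(s)}$ in $H^0(F)$. The monomials are linearly independent, so the induced map $\OO(-s)\to W\otimes\OO$ is nonzero. It lands in the kernel of $W\otimes\OO\to F$. So the lemma applies to $F$ with $\sigma\leq s$, and gives $\mu(F)\geq\varphi(s)=\mu(E_s)$.
\end{proof}

The function $\beta$ is nondecreasing, and $\varphi(s+1)/\varphi(s)\to 1$ as $s\to\infty$. So Theorem \ref{T:small} implies that
$$\beta(\mu)-1\sim\big(\mu^n/n!\big)^{1/(n-1)}\qquad\text{as }\mu\to 0^+.$$
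In particular, $\beta$ and $B$ do not agree at all slopes.

\section{Homogeneous Bundles}

The extremal bundles in Theorems \ref{T:main} and \ref{T:small} are all homogeneous. We now show that any sheaf can be replaced by homogeneous bundles with almost as many sections per unit of rank. Note that, by the Harder--Narasimhan filtration, $\beta(\mu)$ is also the supremum of $h^0(E)/\rk E$ over all torsion-free sheaves with $\mumax(E)\leq\mu$.

\begin{proposition}\label{P:homogeneous}
For every $\mu\geq 0$, $\beta(\mu)$ is the supremum of $h^0(E)/\rk E$ over the globally generated homogeneous bundles $E$ with $\mumax(E)\leq\mu$.
\end{proposition}
\begin{proof}
Let $E$ be torsion-free with $\mumax(E)\leq\mu$, and suppose that $W=H^0(E)$ has dimension $h>0$. We may assume that $E$ is generated by $W$. Let $r$ be its rank, and $M$ be the kernel of $W\otimes\OO\to E$.

Let $R_N$ be the space of forms of degree $N$ on $\End(V)$. For $g\in\GL(V)$, we define
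$$q_g:R_N\otimes W\otimes\OO\to g^*E,\qquad f\otimes w\mapsto f(g)\,g^*w.$$
Let $M_N=\bigcap_g\ker q_g$ and $E_N=(R_N\otimes W\otimes\OO)/M_N$. The kernels are saturated, so finitely many of them already intersect in $M_N$. Thus $E_N$ embeds in a finite sum of sheaves $g^*E$, and $\mumax(E_N)\leq\mu$.

We let $\GL(V)$ act on $R_N$ by right translation, and trivially on $W$. This action permutes the kernels $\ker q_g$, so it preserves $M_N$. Since the action on $\PP$ is transitive, $E_N$ is a homogeneous bundle. No nonzero element of $R_N\otimes W$ is killed by all $q_g$, so
$$h^0(E_N)\geq h\dim R_N.$$

It remains to bound the rank. For some $c$, we can choose $h-r$ generically independent sections $u_1,\dots,u_{h-r}$ of $M(c)$. We view them as $W$-valued forms of degree $c$ on $V$. For $f_j\in R_{N-c}$, the function
$$(g,v)\mapsto\sum_j f_j(g)\,u_j(gv)$$
is a section of $M_N(c)$. Some maximal minor of the $u_j(gv)$ is a nonzero polynomial, as we see by setting $g=1$. So the resulting map $R_{N-c}^{\oplus(h-r)}\otimes\OO\to M_N(c)$ is injective, and
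$$\rk E_N\leq h\dim R_N-(h-r)\dim R_{N-c}.$$
As $N\to\infty$, we have $\dim R_{N-c}/\dim R_N\to 1$. Therefore $\liminf h^0(E_N)/\rk E_N\geq h/r$.
\end{proof}

\section{Application to the Le Potier--Simpson Estimate}\label{S:application}

As in \cite{S}, we pass to $\PP$ by a finite projection.

\subsection{Torsion-free Sheaves}
Let $X$ be a normal projective variety of dimension $n$, and $H$ be an ample and base point free divisor on $X$. We put $d=H^n$, and define slopes by $\mu(E)=c_1(E)H^{n-1}/\rk E$.

\begin{theorem}\label{T:variety}
Let $E$ be a torsion-free sheaf of rank $r$ on $X$ with $\mumax(E)\leq\mu$, where $\mu\geq 0$. Then
$$h^0(X,E)\leq rd\,B(\mu/d)\leq rd\binom{\mu/d+n}{n}.$$
\end{theorem}
\begin{proof}
We choose $n+1$ sections of $\OO_X(H)$ with no common zero. They define a finite morphism $\pi:X\to\PP$ of degree $d$. The sheaf $\pi_*E$ is torsion-free of rank $rd$, and has the same sections as $E$.

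Let $G$ be the maximal destabilizing subsheaf of $\pi_*E$. By adjunction, there is a nonzero map $\pi^*G\to E$. By Lemma \ref{L:standard}, $\pi^*G$ modulo torsion is semistable of slope $d\mu(G)$. Hence $\mumax(\pi_*E)=\mu(G)\leq\mu/d$. Now we apply Theorem \ref{T:main} to $\pi_*E$.
\end{proof}

The line bundles $\OO_X(mH)$ show that the leading term in $\mu$ is optimal for every $X$. The case $X=\PP$ shows that no negative shift is valid for all $X$.

\subsection{Pure Sheaves}\label{ss:pure}
Let $F$ be a sheaf of pure dimension $n$ on a closed subscheme of $\PP^N$. We write its Hilbert polynomial as
$$\chi(F(x))=e\left(\frac{x^n}{n!}+\Big(\nu(F)+\frac{n+1}{2}\Big)\frac{x^{n-1}}{(n-1)!}+\cdots\right).$$
The integer $e$ is the {\em multiplicity} of $F$. The normalization is such that $e$ and $\nu$ are the rank and the slope when $F$ is a torsion-free sheaf on $\PP$. We say that $F$ is {\em semistable} if $\nu(F')\leq\nu(F)$ for all nonzero subsheaves $F'$. Every Gieseker semistable sheaf has this property.

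Let $b_+(x)=b(x)$ for $x\geq -1$, and $b_+(x)=0$ for $x\leq -1$. This is a convex function on $\mathbb{R}$. For sheaves of dimension one on the plane, a Clifford-type bound of the following kind is due to Choi and Chung \cite{CC}.

\begin{theorem}\label{T:pure}
Let $F$ be a semistable sheaf of pure dimension $n$ and multiplicity $e$, and put $m=\nu(F)+\frac{e-1}{2}$. Then
$$h^0(F)\leq\sum_{j=0}^{e-1}b_+(m-j).$$
If $m$ is an integer, then the bound is attained by $\OO_Y(m)$, for any integral hypersurface $Y\subset\PP^{n+1}$ of degree $e$.
\end{theorem}
\begin{proof}
We project from a linear space $\Lambda$ of dimension $N-n-1$ disjoint from the support of $F$. The projection $\pi:\PP^N\setminus\Lambda\to\PP$ is the total space of $\OO(1)^{\oplus(N-n)}$, and it is finite on the support of $F$. So $G=\pi_*F$ has the same sections and the same Hilbert polynomial as $F$. It comes with commuting maps
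$$z_1,\dots,z_{N-n}:G\to G(1),$$
and the subsheaves of $G$ preserved by these maps correspond to the subsheaves of $F$. The torsion subsheaf is preserved, so it is zero by purity. Thus $G$ is torsion-free of rank $e$ and slope $\nu(F)$.

Let $0=G_0\subset G_1\subset\cdots\subset G_l=G$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\cdots>\mu_l$. We bound its gaps by the usual argument for Higgs sheaves. If $\mu_i>\mu_{i+1}+1$, then $\Hom(G_i,(G/G_i)(1))=0$. So $G_i$ is preserved by the maps $z_j$, and it destabilizes $F$. Hence $\mu_i-\mu_{i+1}\leq 1$ for all $i$.

We list the slopes as $x_0\geq\cdots\geq x_{e-1}$, repeating each according to the rank of its factor. Theorem \ref{T:main}, applied to the factors of nonnegative slope, gives
$$h^0(F)\leq\sum_{j=0}^{e-1}b_+(x_j).$$
The sequence $x_j-(m-j)$ is nondecreasing and has sum $0$. So all its partial sums are at most $0$. This says that $(m-j)_j$ majorizes $(x_j)_j$. Since $b_+$ is convex, the bound follows from Karamata's inequality.

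Finally, every nonzero subsheaf of $\OO_Y(m)$ has multiplicity $e$, so $\OO_Y(m)$ is semistable. Projecting from a point outside $Y$, we get $\pi_*\OO_Y(m)=\bigoplus_{j=0}^{e-1}\OO(m-j)$. So $\nu(\OO_Y(m))=m-\frac{e-1}{2}$, and equality holds.
\end{proof}

\end{document}
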